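# Bi-Lipschitz coordinates from coframes with exterior derivative in $L^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heinonen and Keith proved that an Ahlfors regular, linearly locally contractible homology $n$-manifold $X\subset\mathbb R^N$ is locally bi-Lipschitz to $\mathbb R^n$ if it carries an $H^{1,2}$ coframe $\rho$ that extends to $\mathbb R^N$ with $d\rho\in L^\infty$. We remove the extension hypothesis and lower $L^\infty$ to the scale-invariant space $L^n(X)$. A small weak-$L^n$ norm suffices. For every $n\ge3$, neither the exponent nor the smallness can be relaxed. The main tool is a Bourgain–Brezis theorem on such spaces. The method also extends Toro's theorem on $W^{2,2}$ graphs to all dimensions and answers a question of David and Vellis.

## 1. Introduction

### Setting

Let $n\ge2$ and $X\subset\mathbb R^N$, and put $\mu=\mathcal H^n|_X$. Call $X$ *admissible* if it is a homology $n$-manifold in the sense of [HK] and, locally uniformly for $x\in X$ and small $r$,

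- $C_0^{-1}r^n\le\mu(B(x,r))\le C_0r^n$;
- $X\cap B(x,r)$ contracts to a point in $X\cap B(x,C_0r)$.

These are the standing hypotheses of [HK]. We work near a fixed point $o\in X$ and call $n,N,C_0$ the *data*. Balls are open balls of $\mathbb R^N$. Integrals and averages over them are taken with respect to $\mu$. We use three known facts.

**(F1)** $X$ is $n$-rectifiable. Near $o$, its tangent planes have a measurable orientation for which the current $T(\omega)=\int_X\omega$ has no boundary ([HS, 3.28]; [HK, §§2, 4.2]). In particular, Stokes' formula holds on $X$ for compactly supported forms built from Lipschitz functions.

**(F2)** There is a continuous map $\pi$ from an $\mathbb R^N$-neighbourhood of $o$ to $X$ with $|\pi(z)-z|\le C_0\operatorname{dist}(z,X)$, after enlarging $C_0$ ([Se1, §5]; [HK, Prop. 4.2]).

**(F3)** Invariance of domain holds for homology manifolds. Small open sets $V\subset X$ satisfy Poincaré duality $H_c^k(V;\mathbb R)\cong H_{n-k}(V;\mathbb R)$, naturally under inclusions [Br, V.9, V.16].

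Let $P(x)$ be the orthogonal projection onto $T_xX$. Covectors on $T_xX$ are extended by zero on $T_xX^\perp$, so a 1-form on $X$ is an $\mathbb R^N$-valued function. A function $u$ is in $H^{1,q}$ if it is an $L^q$ limit of Lipschitz functions whose tangential differentials converge in $L^q$. Their limit is denoted $Du$.

An *$L$-coframe* is an $n$-tuple $\rho$ of measurable 1-forms on $X$ such that, for a.e. $x$, the map $\rho(x):T_xX\to\mathbb R^n$ preserves orientation and is $L$-bi-Lipschitz. For a bounded 1-form $\alpha$ and a locally integrable 2-form $\sigma$ on $X$, we write $d\alpha=\sigma$ if
$$\int_X\alpha\wedge d\zeta=\int_X\sigma\wedge\zeta$$
for all smooth $(n-2)$-forms $\zeta$ compactly supported near $o$. By Stokes' formula and approximation, $\alpha\in H^{1,q}$ implies $d\alpha\in L^q$.

### Previous results

A *Cartan–Whitney presentation* is a coframe that is the restriction of Whitney flat forms. These are forms on an open subset of $\mathbb R^N$ with $\rho,d\rho\in L^\infty$. For such $\rho$, Heinonen and Sullivan [HS] proved that $F_o(x)=\int_{[o,x]}\rho$ is a branched covering near $o$. The main theorem of Heinonen and Keith is the following.

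**Theorem** ([HK, Theorems 1.2 and 1.4]). *If $X$ is admissible and $\rho\in H^{1,2}$ is a Cartan–Whitney presentation near $o$, then $F_o$ is bi-Lipschitz near $o$.*

To my knowledge this is still the best result of its kind. Frames in $\mathbb R^n$ with unbounded $d\rho$ were studied in [HPR], where the conclusions concern quasiregular blow-up limits.

There are also criteria in terms of curvature or flatness.

- Toro [To1] and Müller–Šverák [MS] parametrized surfaces with second fundamental form in $L^2$, including $W^{2,2}$ graphs.
- In even dimensions $n\geq4$, Martino and Rivière [MR] obtained controlled coordinates for weak immersions with second fundamental form small in $W^{n/2-1,2}$. This is stronger than smallness in $L^n$.
- The Reifenberg-type criteria of [To2, DT] require square summability of flatness over scales.
- David and Vellis [DV] treated manifolds with finite supercritical Menger energy and asked about the critical exponent.

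### New results

Fix $p\in(n-1,n]$ and define the Morrey norm
$$[\sigma]_s=\sup\Big\{\Big(t^{p-n}\int_{B(x,t)}|\sigma|^p\Big)^{1/p}:\ x\in X,\ B(x,t)\subset B(o,s)\Big\}.$$
Then $[\sigma]_s\le C\|\sigma\|_{L^n(B(o,s))}$. If $p<n$, we also have $[\sigma]_s\le C\|\sigma\|_{L^{n,\infty}(B(o,s))}$.

**Theorem 1.** *Let $X$ be admissible and let $\rho\in H^{1,2}$ be an $L$-coframe near $o$. There are $\varepsilon_0,\varepsilon_1,C>0$, depending only on the data, $L$ and $p$, with the following properties.*

*(i) Every Lipschitz map $F$ into $\mathbb R^n$ with $\|dF-\rho\|_\infty\le\varepsilon_0$ near $o$ is a bi-Lipschitz homeomorphism from a neighbourhood of $o$ in $X$ onto an open subset of $\mathbb R^n$.*

*(ii) Such a map exists if $d\rho\in L^n$ near $o$, or more generally if $\lim_{s\to0}[d\rho]_s<\varepsilon_1$. It can be chosen so that*
$$\|dF-\rho\|_{L^\infty(B(o,s))}\le C[d\rho]_{Cs}\qquad\text{for all small }s.$$

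Thus **an admissible space with local coframes $\rho\in H^{1,2}$ satisfying $d\rho\in L^n$ is locally bi-Lipschitz to $\mathbb R^n$.** In particular, any coframe in $H^{1,n}$ suffices. For $n=2$, the flatness hypothesis of [HK] can simply be deleted.

Theorem 1 contains the Heinonen–Keith theorem. A Cartan–Whitney presentation has $d\rho\in L^\infty(X)$. Part (i) applies to the specific map $F_o$, because $\|dF_o-\rho\|_{L^\infty(B(o,s))}=O(s)$ by [HK, §3.3].

**Theorem 2 (sharpness).** *For every $n\ge3$ there is an admissible $X$ that is not a topological manifold at $o$, but has a coframe near $o$ with $\rho\in H^{1,q}$ for all $q<n$ and $d\rho\in L^{n,\infty}$.*

Under our hypotheses the radial integral $F_o$ has no meaning. The next theorem replaces it.

**Theorem 3.** *Let $X$ be admissible. There is $C$, depending only on the data and $p$, such that the following holds for small $r$. If $\alpha$ is a bounded 1-form on $X\cap B(o,Cr)$ with $[d\alpha]_{Cr}<\infty$, then there is a Lipschitz function $f$ on $X\cap B(o,r)$ with*
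$$\|df-\alpha\|_{L^\infty(B(o,s))}\le C[d\alpha]_{Cs}\qquad(0<s\le r).$$

For $X=\mathbb R^n$ and $p=n$, the existence of such an approximate primitive is due to Bourgain and Brezis [BB].

The same method gives results in which no coframe is assumed.

**Theorem 4.** *In each of the following cases, for every $\varepsilon>0$, every point of $X$ has a neighbourhood that is $(1+\varepsilon)$-bi-Lipschitz to an open subset of $\mathbb R^n$.*

*(a) $X$ is admissible and its Gauss map $P$ is in $H^{1,n}_{\rm loc}$.*

*(b) $X\subset\mathbb R^{n+1}$ is the graph of a function in $W^{2,n}_{\rm loc}(\mathbb R^n)$.*

*(c) $X\subset\mathbb R^N$ is a compact linearly locally contractible $n$-manifold without boundary, and*
$$\int_{X^{n+2}}\mathcal K^{\,n(n+2)}\,d\mu^{n+2}<\infty,\qquad \mathcal K(x_0,\dots,x_{n+1})=\frac{\mathcal H^{n+1}(\operatorname{conv}\{x_i\})}{(\operatorname{diam}\{x_i\})^{n+2}}.$$

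Part (b) is Toro's theorem when $n=2$. Part (c) answers the question posed after Theorem 1.9 of [DV].

**Borrowed ideas.** The loop-cutting step in §2 adapts the surgery lemma of Hernandez and Spector [HeSp]; see also [CGHS]. Section 3 is in the spirit of Semmes's quantitative topology [Se1]. The comparison in §5 between the size of a branch set and the singular set of a Sobolev function comes from [HKi, HK]. The use of moving frames in §7 follows Hélein's approach to surfaces.

Throughout, centres of balls are near $o$ and radii are small. A set is *$R$-separated* if distinct points of it are at distance at least $R$.

## 2. Approximate cocycles

Let $Y\subset\mathbb R^N$ and let $I:Y\times Y\to\mathbb R$ be antisymmetric. Define
$$a(x,R)=R^{-1}\sup\{|I(x,y)+I(y,z)+I(z,x)|:\ y,z\in Y,\ \operatorname{diam}\{x,y,z\}\le R\}.$$

**Lemma 2.1.** *Let $0\le\theta<1$. Suppose that*
$$\sum_{x\in S}a(x,R)\le\varepsilon m^\theta\tag{2.1}$$
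*whenever $R>0$, $m\geq1$, and $S\subset Y$ is $R$-separated with at most $m$ points and diameter at most $mR$. Then there is $f:Y\to\mathbb R$ with*
$$|f(y)-f(x)-I(x,y)|\le C_\theta\,\varepsilon|x-y|\qquad(x,y\in Y).$$

*Proof.* For a chain $x_0,\dots,x_l$ in $Y$, put $t_i=\sum_{j\le i}|x_j-x_{j-1}|$. Its *length* is $\ell=t_l$ and its *defect* is
$$D=\sum_{i=1}^l I(x_{i-1},x_i)-I(x_0,x_l).$$
Call the chain *straight* if $|x_i-x_j|\ge|t_i-t_j|/2$ for all $i,j$.

*Step 1: straight chains satisfy $|D|\le C_1\varepsilon\ell$.* For a half-open dyadic subinterval $J$ of $[0,2\ell)$, let $D(J)$ be the defect of the subchain with $t_i\in J$, and let $x_J$ be its first point. Empty subchains have defect zero and are omitted from the sums below. If $J',J''$ are the halves of $J$, then $D(J)-D(J')-D(J'')$ is a sum over at most two triangles with vertex $x_J$ and diameter at most $|J|$. Also $D(J)=0$ for all sufficiently short $J$. Hence
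$$|D|\le2\sum_J|J|\,a(x_J,|J|).$$
In generation $k$ there are $2^k$ intervals, of length $R=2^{1-k}\ell$. By straightness, the points $x_J$ of every third interval form an $R$-separated set. By (2.1), this generation contributes at most $12\varepsilon\ell\,2^{-k(1-\theta)}$. Now sum over $k$.

*Step 2: all chains satisfy $|D|\le K\varepsilon\ell$, where $K=2(C_1+1)$.* We use induction on $l$. If the chain is not straight, choose $i<j$ with $|x_i-x_j|<(t_j-t_i)/2$ and $j-i$ minimal. Then $j\ge i+2$, and $x_i,\dots,x_{j-1}$ is straight. Step 1 and the case $m=1$ of (2.1) give
$$|D(x_i,\dots,x_j)|\le(C_1+1)\varepsilon(t_j-t_i).$$
Deleting $x_{i+1},\dots,x_{j-1}$ changes the defect by $D(x_i,\dots,x_j)$. It reduces the length by at least $(t_j-t_i)/2$. This closes the induction.

*Step 3.* Fix $x_*\in Y$. Let $f(x)$ be the infimum of $\sum I(x_{i-1},x_i)+K\varepsilon\ell$ over all chains from $x_*$ to $x$. Step 2 gives $f(x)\ge I(x_*,x)>-\infty$. Appending a point to a chain gives $f(y)\le f(x)+I(x,y)+K\varepsilon|x-y|$. Exchanging $x$ and $y$ finishes the proof. ∎

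## 3. Test forms with uniform bounds

In §§3–5, $X$ is admissible. Put $U_\delta=\{z:\operatorname{dist}(z,X)<\delta\}$. Let $\mathcal D^k(B)$ denote the smooth $k$-forms on $\mathbb R^N$ with compact support in $B$.

**Lemma 3.1.** *Let $x\in X$ be near $o$ and let $r$ be small.*

*(a) For some $A$ depending only on the data, there is $\omega\in\mathcal D^n(B(x,Ar))$ with*
$$d\omega=0\text{ on }U_{r/A},\qquad T(\omega)=1,\qquad\|\omega\|_\infty\le Ar^{-n}.$$

*(b) For each $A\ge1$ there is $A'$, depending only on $A$ and the data, with the following property. Let $k\in\{n-1,n\}$ and let $\omega\in\mathcal D^k(B(x,Ar))$ be closed on $U_{r/A}$. If $k=n$, assume $T(\omega)=0$. Then there is $\eta\in\mathcal D^{k-1}(B(x,A'r))$ with*
$$d\eta=\omega\text{ on }U_{r/A'},\qquad\|\eta\|_\infty\le A'r\|\omega\|_\infty.$$

*Proof.* Rescale so that $x=0$ and $r=1$, and write $B_s=B(0,s)$. We first find the forms without bounds. The bounds then come from a finiteness argument.

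*Step 1: topology.* For $Y\subset\mathbb R^N$ put
$$H_s^k(Y)=\varinjlim_{t<s}H^k(Y,Y\setminus\overline B_t;\mathbb R).$$
By excision this depends only on $Y\cap B_s$. For $Y=X$ it equals $H_c^k(X\cap B_s)$. For open $Y$, de Rham's theorem identifies it with the cohomology of smooth forms on $Y$ that vanish outside some $\overline B_t$ with $t<s$. By (F1), $T$ is a linear functional on each $H_s^n(U_\delta)$.

Let $0<\delta\le1$ and $\delta'=\delta/(2C_0)$. On $U_{\delta'}$ the map $\pi$ moves points by less than $\delta/2$. It is therefore homotopic to the inclusion along segments in $U_\delta$. So it induces
$$\pi^*:H_s^k(X)\to H_{s+1}^k(U_{\delta'}),\qquad \pi^*([\omega]|_X)=[\omega]\quad\text{for }[\omega]\in H^k_s(U_\delta).\tag{3.1}$$
Define $\tau=T\circ\pi^*$ on $H_s^n(X)$. This functional is independent of $\delta$ and compatible with increasing $s$. It satisfies $\tau([\omega]|_X)=T(\omega)$.

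We claim that $\tau\ne0$ for every $s$. Choose a point of $X\cap B_s$ where the blow-ups of $T$ converge to an oriented plane $V$ with multiplicity one. By Ahlfors regularity, the blow-ups of $X$ also converge to $V$ as sets. In coordinates $(v,w)\in V\times V^\perp$ centred at that point, set
$$\omega_t=t^{-n}\varphi(v/t)\chi(w/t)\,dv.$$
Here $\varphi,\chi$ are smooth and compactly supported, $\int\varphi=1$, and $\chi=1$ near $0$. For small $t$ this form is closed near $X$, and $T(\omega_t)\to1$. This proves the claim.

By (F3), the map $H_s^k(X)\to H_{C_0s}^k(X)$ is identified with
$$H_{n-k}(X\cap B_s)\to H_{n-k}(X\cap B_{C_0s}).$$
By contractibility it is zero for $k=n-1$ and has rank one for $k=n$. In the latter case its kernel is $\ker\tau$, because $\tau\neq 0$ factors through it. With (3.1) we obtain:

- **(a′)** For $\delta=1/(2C_0)$ and $S=2$, there is a closed $n$-form $\omega$ on $U_\delta$ that vanishes outside $B_S$ and has $T(\omega)=1$.
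- **(b′)** For $\delta=1/(2C_0A)$ and $S=C_0A+1$, every $\omega$ as in (b) has a primitive on $U_\delta$ that vanishes outside $B_S$.

*Step 2: finitely many models.* Given $\delta$ and $S$, set
$$W=B_{S+2}\cap\bigcup\Big\{B(z,\delta/2):\ z\in\tfrac{\delta}{4\sqrt N}\mathbb Z^N,\ \operatorname{dist}(z,X)<\delta/2\Big\}.$$
Then $U_{\delta/4}\cap B_{S+2}\subset W\subset U_\delta$. For fixed $\delta,S,N$, only finitely many sets $W$ are possible.

For each of them fix $\chi_W\in C_c^\infty(W;[0,1])$ that equals $1$ at distance at least $\delta/8$ from $\mathbb R^N\setminus W$. If a form vanishes outside $\overline B_{S+1}$, multiplication by $\chi_W$ does not change it on $U_{\delta/8}$.

*Step 3: proof of (a).* Take $\delta,S$ from (a′). By slicing, for some $t\in(5,6)$ the restriction $T_t$ of $T$ to $B_t$ is an integral current with mass and boundary mass at most $C$. Apply the deformation theorem [Fe, 4.2.9] with grid size $\delta/(100N)$. It gives $T_t=T'+Q+\partial R$, where

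- $T'$ is an integer chain of the grid, with mass at most $C$;
- $T'$ and $R$ are supported in $U_{\delta/8}\cap B_7$;
- $Q$ is supported outside $B_4$.

So $T$ and $T'$ agree on forms in $\mathcal D^n(B_4)$ that are closed on $U_{\delta/8}$.

Only finitely many pairs $(W,T')$ occur. By (a′), for each of them we can fix a closed form $\omega$ on $W$ that vanishes outside $B_2$ and has $T'(\chi_W\omega)=1$. The finitely many forms $\chi_W\omega$ prove (a).

*Step 4: proof of (b).* Assume $\|\omega\|_\infty\le1$. Let $\psi$ be a mollifier supported in $B_{1/(2A)}$, and set
$$K\omega(z)=\int\!\!\int_0^1(\iota_h\omega)(z-th)\,dt\,\psi(h)\,dh.$$
Cartan's formula gives $\omega-\psi*\omega=dK\omega$ on $U_{1/(2A)}$. Moreover $K\omega\in\mathcal D^{k-1}(B_{2A})$ is bounded by $C$. So we may replace $\omega$ by $\psi*\omega$ and $A$ by $2A$. The forms $\omega$ then range over a fixed bounded subset of $C^\infty$.

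Take $\delta,S$ from (b′), and fix $W$. Let $Z$ be the space of closed smooth $k$-forms on $W$ that vanish outside $\overline B_S$ and integrate to zero over all smooth relative cycles of $(W,W\setminus\overline B_S)$. Let $E$ be the space of smooth $(k-1)$-forms $\eta$ on $W$ that vanish outside $\overline B_{S+1}$ and have $d\eta\in Z$.

Both are Fréchet spaces, and $d:E\to Z$ is onto by de Rham's theorem. Hence it is open. The image of $\{\eta:\sup_{\operatorname{spt}\chi_W}|\eta|<1\}$ therefore absorbs every bounded subset of $Z$.

By (b′), $\omega|_W\in Z$. So $\omega|_W$ has a primitive $\eta\in E$ with $|\chi_W\eta|\le C(W,A)$. As there are finitely many $W$, the form $\chi_W\eta$ proves (b). ∎

## 4. Proof of Theorem 3

### A substitute for the line integral

Let $Y=X\cap B(o,2r)$ and $r_k=2^{2-k}r$ for $k\ge0$. For each vertex $v=(x,k)$ with $x\in Y$, choose $\omega_v$ from Lemma 3.1(a), with centre $x$ and radius $r_k$.

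Call $v=(x,k)$ and $w=(y,l)$ *adjacent* if $|k-l|\le1$ and $|x-y|\le\max(r_k,r_l)$. For adjacent vertices, Lemma 3.1(b) gives forms $\eta_{vw}=-\eta_{wv}\in\mathcal D^{n-1}(B(x,Cr_k))$ with
$$d\eta_{vw}=\omega_w-\omega_v\text{ on }U_{r_k/C},\qquad|\eta_{vw}|\le Cr_k^{1-n}.$$
These choices do not depend on $\alpha$. Define
$$c(v,w)=-\int_X\alpha\wedge\eta_{vw},\qquad\text{so that}\qquad|c(v,w)|\le Cr_k\operatorname*{avg}_{B(x,Cr_k)}|\alpha|.$$

Consider a closed path of at most four edges through $(x,k)$. The sum of its forms $\eta_{vw}$ is closed on $U_{r_k/C}$. By Lemma 3.1(b) in degree $n-1$, this sum equals $d\zeta$ near $X$, where $\zeta\in\mathcal D^{n-2}(B(x,Cr_k))$ and $|\zeta|\le Cr_k^{2-n}$. The definition of $d\alpha$ and Hölder's inequality give
$$\Big|\sum_{\rm path}c(v,w)\Big|\le Cr_k^{2-n/p}\|d\alpha\|_{L^p(B(x,Cr_k))}.\tag{4.1}$$

For $|x-y|\le r_k$, set
$$h_k(x)=\sum_{j\ge k}c\big((x,j+1),(x,j)\big),\qquad I_k(x,y)=h_k(x)+c\big((x,k),(y,k)\big)-h_k(y).$$
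The series converges because $\alpha$ is bounded. Let $I^\alpha(x,y)=I_k(x,y)$ for the largest such $k$, and let $I^\alpha(x,x)=0$. Then $I^\alpha$ is antisymmetric, depends linearly on $\alpha$, and satisfies
$$|I^\alpha(x,y)|\le C\sum_{r_k<2|x-y|}r_k\Big(\operatorname*{avg}_{B(x,Cr_k)}|\alpha|+\operatorname*{avg}_{B(y,Cr_k)}|\alpha|\Big).\tag{4.2}$$
Hölder's inequality and Ahlfors regularity then give
$$|I^\alpha(x,y)|\le C|x-y|\Big(\operatorname*{avg}_{B(x,C|x-y|)}|\alpha|^{2n}\Big)^{1/(2n)}.\tag{4.3}$$
Estimates (4.2) and (4.3) hold for every bounded $\alpha$, with no condition on $d\alpha$.

If $\alpha=du$ with $u$ Lipschitz, Stokes' formula gives $c(v,w)=T(u\omega_w)-T(u\omega_v)$. Also $T(u\omega_{(x,k)})\to u(x)$ as $k\to\infty$. The sums telescope, and
$$I^{du}(x,y)=u(y)-u(x).\tag{4.4}$$

Now let $x$ be a Lebesgue point of a bounded form $\alpha$, and put $u(z)=\alpha(x)\cdot z$. Then
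$$|\alpha(z)-du(z)|=|P(z)(\alpha(z)-\alpha(x))|\le|\alpha(z)-\alpha(x)|.$$
Applying (4.3) to $\alpha-du$, and (4.4) to $u$, we obtain
$$I^\alpha(x,y)=\alpha(x)\cdot(y-x)+o(|y-x|)\qquad(y\to x).\tag{4.5}$$

### Construction of the primitive

The difference $I_k(x,y)-I_{k+1}(x,y)$ is a sum around four edges. The expression $I_k(x,y)+I_k(y,z)+I_k(z,x)$ is a sum around three edges.

Given a triangle, replace $I^\alpha$ on each side by $I_k$, where $r_k$ is comparable to the diameter. Each error is bounded by (4.1). Since $p>n-1\ge n/2$, the errors form convergent geometric series. Thus the function $a$ of §2, formed from $I^\alpha$, satisfies
$$a(x,R)\le CR^{1-n/p}\|d\alpha\|_{L^p(B(x,CR))}\qquad(R\le4r).$$

Restrict $I^\alpha$ to $Y_j=X\cap B(o,s_j)$, where $s_j=2^{1-j}r$ and $j\ge0$. Put $\kappa_j=[d\alpha]_{Cs_j}$. It suffices to check (2.1) for $R\le2s_j$.

Let $S\subset Y_j$ be as in Lemma 2.1. The balls $B(x,CR)$, $x\in S$, have bounded overlap. They lie in one ball of radius $C\min(mR,s_j)$. By Hölder's inequality,
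$$\sum_{x\in S}a(x,R)\le CR^{1-n/p}\,m^{1-1/p}\,\kappa_j(mR)^{n/p-1}=C\kappa_j\,m^{(n-1)/p}.$$
Since $(n-1)/p<1$, Lemma 2.1 gives functions $f_j$ on $Y_j$, normalized by $f_j(o)=0$, with
$$|f_j(y)-f_j(x)-I^\alpha(x,y)|\le C\kappa_j|x-y|.$$
By (4.3) they are uniformly Lipschitz. By (4.5), $|df_j-\alpha|\le C\kappa_j$ a.e. on $Y_j$.

Take a partition of unity $\chi_j$ on $B(o,r)\setminus\{o\}$, with $\chi_j$ supported in $\{s_j/4<|z-o|<s_j\}$ and $|d\chi_j|\le C/s_j$. The function $f=\sum\chi_jf_j$ is Lipschitz, and
$$df-\alpha=\sum_j\chi_j(df_j-\alpha)+\sum_j\big(f_j-I^\alpha(o,\cdot)\big)\,d\chi_j.$$
The $j$-th terms are bounded by $C\kappa_j$, and the supports have bounded overlap. This proves Theorem 3. ∎

### Two consequences

Apply (4.2) and (4.4) to a Lipschitz function $u$, and average over $x,y$ in a ball. This recovers Semmes's Poincaré inequality:
$$\operatorname*{avg}_{B(x,s)}|u-u_{B(x,s)}|\le Cs\operatorname*{avg}_{B(x,Cs)}|Du|.\tag{4.6}$$
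Here $u_B$ is the mean of $u$ over $B$. The inequality passes to $H^{1,q}$ by approximation.

**Lemma 4.1.** *There is $\lambda\ge2$, depending only on the data, with the following property. Let $u$ be a Lipschitz map on $X\cap B(x,\lambda s)$ with $|du|\le M$ and $\operatorname{avg}_{B(x,\lambda s)}|du|\le\delta$. Then:*

1. *the oscillation of $u$ on $X\cap\overline B(x,s)$ is at most $C_M\,\delta^{1/(2n)}s$;*
2. *$u$ is $C\delta^{1/2}$-Lipschitz on a Borel set $G\subset X\cap B(x,s)$ with $\mu(B(x,s)\setminus G)\le C\delta^{1/2}s^n$.*

*Proof.* The first statement follows from (4.3) and (4.4). For the second, let $G$ be the set where the maximal function of $|du|\mathbf 1_{B(x,\lambda s)}$ is at most $\delta^{1/2}$. Use (4.2), (4.4) and the weak $(1,1)$ inequality. ∎

## 5. Proof of Theorem 1

Let $\Omega\subset X$ be a small open neighbourhood of $o$. In the next three lemmas, $F:\Omega\to\mathbb R^n$ is Lipschitz and $dF$ is an $L$-coframe. The first lemma is a version of the Reshetnyak theorem of Heinonen and Rickman [HR]. We give a direct proof.

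**Lemma 5.1.** *The map $F$ is open and has discrete fibres. There is a function $i:\Omega\to\{1,2,\dots\}$ such that the measures*
$$\nu_y=\sum_{F(x)=y}i(x)\,\delta_x$$
*depend vaguely continuously on $y$. For a.e. $y$, $\nu_y$ is counting measure on $F^{-1}(y)$. Moreover, $i(x)=1$ if and only if $F$ is injective near $x$, and in that case $F$ is bi-Lipschitz near $x$.*

*Proof.* For a bounded compactly supported Borel function $\varphi$ on $\Omega$, put $\varphi_*(y)=\sum_{F(x)=y}\varphi(x)$. By the area formula, $\varphi_*\in L^1(\mathbb R^n)$.

Suppose that $\varphi$ is Lipschitz, and write $d\varphi=\sum c_j\,dF_j$. For $\psi\in C_c^\infty(\mathbb R^n)$, Stokes' formula and the area formula give
$$0=\int_Xd(\varphi\,\psi\circ F)\wedge dF_2\wedge\dots\wedge dF_n=\int_{\mathbb R^n}\big(\varphi_*\,\partial_1\psi+(c_1)_*\,\psi\big).$$
The other coordinates are treated in the same way. Hence
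$$\varphi_*\in W^{1,1}(\mathbb R^n),\qquad|\nabla\varphi_*|\le L\,|d\varphi|_*.$$

Take nonnegative Lipschitz cutoffs $\varphi_1,\dots,\varphi_{n+2}$ with $\varphi_j=1$ on $\operatorname{spt}\varphi_{j+1}$. Then $|\nabla(\varphi_{j+1})_*|\le C(\varphi_j)_*$. Iterating the Sobolev embedding shows that $(\varphi_{n+2})_*$ is bounded. So $F$ has essentially bounded multiplicity on compact sets. Consequently $\varphi_*$ has a Lipschitz representative $\widetilde\varphi$ for every compactly supported Lipschitz $\varphi$.

For each $y$, the positive functional $\varphi\mapsto\widetilde\varphi(y)$ is a Radon measure $\nu_y$ supported on $F^{-1}(y)$. It depends vaguely continuously on $y$. Testing on a countable dense family shows that, for a.e. $y$, it is counting measure on the fibre. By continuity, every $\nu_y$ is a locally finite sum of point masses with integer weights. Put $i(x)=\nu_{F(x)}(\{x\})$.

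Choose $\varphi\ge0$ equal to $1$ near $x$, with support so small that $\widetilde\varphi(F(x))=i(x)$. If $i(x)=0$, then $\widetilde\varphi<1$ near $F(x)$. Some neighbourhood of $x$ then has image of measure zero, contradicting the area formula. So $i\ge1$, and the fibres are discrete. Also $\widetilde\varphi>0$ near $F(x)$ for arbitrarily small supports, so $F$ is open.

If $i(x)=1$, then $\widetilde\varphi<2$ near $F(x)$, so $F$ is injective near $x$. Conversely, suppose $F$ is injective on an open set $O$. For Lipschitz $\varphi$ compactly supported in $O$, continuity gives $\widetilde\varphi=\varphi\circ(F|_O)^{-1}$ on $F(O)$. Hence $i=1$ on $O$. Taking $\varphi$ to be cut-off coordinate functions shows that $(F|_O)^{-1}$ is locally Lipschitz. ∎

**Lemma 5.2.** *There is $\delta>0$, depending only on the data and $L$, with the following property. If $x\in\Omega$, $X\cap B(x,\lambda s)\subset\Omega$, and*
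$$\operatorname*{avg}_{B(x,\lambda s)}|dF-A|\le\delta$$
*for some constant $n\times N$ matrix $A$, then $i(x)=1$.*

*Proof.* After doubling $\delta$, we may assume that $A=dF(z_0)$ at a point $z_0$ where the coframe bounds hold. Put $Q=1-P(z_0)$. Then $AQ=0$, and
$$|v|\le L|Av|+|Qv|\qquad(v\in\mathbb R^N).$$
So the map $u(z)=(F(z)-Az,\,Qz)$ satisfies
$$|y-z|\le L|F(y)-F(z)|+2L|u(y)-u(z)|.\tag{5.1}$$
For $w\in\mathbb R^N$ and a.e. $z$,
$$|P(z)Qw|\le L|dF(z)Qw|=L|(dF(z)-A)Qw|.$$
Since $du=((dF-A)P,\,QP)$, it follows that $|du|\le C|dF-A|$.

Apply Lemma 4.1 to $u$. For small $\delta$, (5.1) shows that $F$ is injective on $G$. It also shows that $|F-F(x)|\ge s/(2L)$ on $X\cap\partial B(x,s)$.

On the ball $\{|y-F(x)|<s/(2L)\}$, the integer $\nu_y(B(x,s))$ is therefore continuous in $y$. So it is constant and at least $i(x)$. The image of $(X\cap B(x,s))\setminus G$ has measure at most $C\delta^{1/2}s^n$. For small $\delta$ we can choose $y$ in this ball, outside that image, with $\nu_y$ equal to counting measure. Then $i(x)\le\nu_y(B(x,s))\le1$. ∎

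The next fact is classical; compare [HK, §3.3].

**Lemma 5.3.** *If the closed set $\mathcal B=\{i\ge2\}$ has $\mathcal H^{n-2}(\mathcal B)=0$, then it is empty.*

*Proof.* This is trivial for $n=2$, so let $n\ge3$ and $x\in\Omega$. Choose a small ball $B(x,t)$ whose boundary misses the fibre of $x$. Choose a ball $B'\subset\mathbb R^n$ about $F(x)$ that misses $F(X\cap\partial B(x,t))$. Let $D$ be the component of $B(x,t)\cap F^{-1}(B')$ containing $x$. Then $F:D\to B'$ is proper and open, hence onto.

The set $Z=F(\mathcal B\cap D)$ is closed in $B'$ and $\mathcal H^{n-2}$-null. So $B'\setminus Z$ is connected and simply connected [MRV, Lemma 3.3]. Over this set, $F|_D$ is a proper local homeomorphism, hence a covering. It therefore has a section $g$.

The section is locally Lipschitz, with $|Dg|\le L$ a.e. Almost every segment misses $Z$, so $g$ is $L$-Lipschitz. By properness it extends to a section $g:B'\to D$. The set $g(B')$ is open by invariance of domain. It is closed in $D$, being the fixed-point set of $g\circ F$. So $g(B')=D$, and $F$ is injective near $x$. ∎

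*Proof of Theorem 1.* (i) If $\varepsilon_0\le1/(2L)$, then $dF$ is a $2L$-coframe. Take also $\varepsilon_0\le\delta/2$, where $\delta$ is given by Lemma 5.2 for $2L$.

Since $|D\rho|^2\in L^1$, the standard covering argument [EG, §2.4.3] gives
$$s^{2-n}\int_{B(x,s)}|D\rho|^2\to0\qquad(s\to0)$$
for $\mathcal H^{n-2}$-a.e. $x$. At such a point, (4.6) shows that the mean oscillation of $\rho$ tends to zero. Lemma 5.2 then gives $i(x)=1$. By Lemma 5.3, $i\equiv1$, and Lemma 5.1 proves (i).

(ii) Apply Theorem 3 to each component of $\rho$, and take $\varepsilon_1=\varepsilon_0/C$. If $d\rho\in L^n$, then $[d\rho]_s\to0$ as $s\to0$. ∎

**Remark.** The Sobolev hypothesis was used only to ensure that
$$\liminf_{s\to0}\operatorname*{avg}_{B(x,s)}|\rho-\rho_{B(x,s)}|<\delta/2$$
at $\mathcal H^{n-2}$-a.e. $x$. Theorem 1 holds under this weaker assumption.

## 6. Proof of Theorem 2

It suffices to find a homology $n$-manifold $X\subset\mathbb R^N$ with the following properties:

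- $X$ is locally contractible and is not a manifold at $o=0$;
- $X\setminus\{0\}$ is a smooth submanifold;
- near $0$, $X$ is invariant under $z\mapsto z/2$, and the quotient of the punctured germ is a closed parallelizable manifold $M$.

Indeed, self-similarity gives Ahlfors regularity. It also upgrades local contractibility at $0$ to linear contractibility of balls centred at $0$. A ball $B(x,r)$ with $r\geq c|x|$ lies in $B(0,Cr)$, and balls with $r<c|x|$ are handled by smoothness. So $X$ is admissible.

Let $\varpi$ be the projection to $M$, let $\vartheta$ be a smooth coframe on $M$, and set $\rho=|z|\,\varpi^*\vartheta$. Its coefficients are invariant under $z\mapsto z/2$. So, with the appropriate orientation, $\rho$ is a coframe with $|D\rho|\le C/|z|$. Cutting off at radius $t$ costs $O(t^{n-q})$ in the $q$-energy. Hence $\rho\in H^{1,q}$ for all $q<n$. Finally, $|d\rho|\le C/|z|$, which belongs to $L^{n,\infty}$.

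*The case $n\ge4$.* Let $\Delta$ be the Poincaré homology 3-sphere with an open ball removed. It is acyclic and parallelizable. Let $\Sigma=\partial(\Delta\times D^{n-3})$, with corners smoothed. Then $\Sigma$ is a homology $(n-1)$-sphere, and $T\Sigma\oplus\mathbb R$ is trivial. Also $\pi_1(\Sigma)\ne1$, because $\Sigma$ retracts onto a copy of $\Delta$.

Embed $\Sigma$ smoothly in $S^{N-1}$ and let $X$ be the cone over it. This is a homology manifold, and its vertex is not a manifold point. The quotient $M=\Sigma\times S^1$ is parallelizable.

*The case $n=3$.* We use a variant of Semmes's construction [Se2]. Let $h$ be the standard orientation-preserving Whitehead embedding of a solid torus $K$ into its interior. Let $\mathrm{Wh}=\bigcap_kh^k(K)$ be the Whitehead continuum. The space $(\operatorname{int}K)/\mathrm{Wh}$ is a locally contractible homology 3-manifold, and it is not a manifold at the collapsed point [Da].

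Glue the two boundary tori of $K\setminus\operatorname{int}h(K)$ by $h$. This gives a closed orientable 3-manifold $M$, which is parallelizable by Stiefel's theorem. It also gives a projection $\varpi:K\setminus\mathrm{Wh}\to M$.

Choose a smooth function $t$ on $K\setminus\mathrm{Wh}$ with $t\circ h=t+1$, and a smooth embedding $j:M\to S^{N-1}$. The map
$$z\mapsto2^{-t(z)}j(\varpi(z)),\qquad\mathrm{Wh}\mapsto0,$$
embeds $(\operatorname{int}K)/\mathrm{Wh}$ in $\mathbb R^N$ and conjugates $h$ to $z\mapsto z/2$. Its image has the required properties. ∎

## 7. Proof of Theorem 4

For an arbitrary set $X\subset\mathbb R^N$ and $x\in X$, put
$$\beta(x,r)=\frac1r\,\inf_V\ \sup_{y\in X\cap B(x,r)}\operatorname{dist}(y-x,V),$$
where $V$ ranges over $n$-dimensional linear subspaces. The following criterion requires no summability over scales.

**Proposition 7.1.** *Let $O$ be a neighbourhood of $o$ in $X$. Suppose that, for some $c>0$ and $q<\infty$:*

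1. *for $x\in O$ and small $r$, the set $X\cap B(x,r)$ is not contained in the $cr$-neighbourhood of any affine $(n-1)$-plane;*
2. *$\sup_S\sum_{x\in S}\beta(x,r)^q\to0$ as $r\to0$, where $S$ ranges over the $r$-separated subsets of $O$.*

*Then, for every $\varepsilon>0$, some neighbourhood of $o$ admits a $(1+\varepsilon)$-bi-Lipschitz embedding into $\mathbb R^n$.*

*Proof.* Since $\beta\le1$, we may assume $q>N$. Let $\varepsilon$ be small. Choose a small $r$ so that the sums in (2) are at most $\varepsilon^q$ at all scales up to $100r$. Put
$$Y=X\cap B(o,r/2),\qquad r_k=2^{-k}r,\qquad b_k(x)=\beta(x,100r_k).$$

*Planes.* Let $P_{x,k}$ be the projection onto an optimal subspace for $\beta(x,2r_k)$. By (1), each set $X\cap B(y,t)$ contains points $y_1,\dots,y_n$ with
$$|(y_1-y)\wedge\dots\wedge(y_n-y)|\ge(ct)^n.\tag{7.1}$$
Two $n$-dimensional subspaces that both pass within $bt$ of all the vectors $y_i-y$ are therefore at angle at most $Cb$. Comparing with an optimal subspace for $b_k(x)$ gives
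$$|P_{y,l}-P_{x,k}|\le Cb_k(x)\qquad\text{if }|x-y|\le20r_k\text{ and }|k-l|\le1.$$

Let $\Omega_k=\{z:\operatorname{dist}(z,Y)<2r_k\}$. Average the $P_{y,k}$ over a maximal $r_k$-separated subset of $Y$, using a standard partition of unity subordinate to the balls $B(y,4r_k)$. Then project to the Grassmannian. This gives smooth projection fields $P_k$ on $\Omega_k$, with $P_0$ constant. On $B(x,2r_k)$, for $x\in Y$, they satisfy
$$r_k|DP_k|+|P_k-P_{k-1}|+|P_k-P_{x,k}|\le Cb_k(x).$$
Terms with index $-1$ are omitted.

*Frames.* For nearby projections $P,P'$, let $\mathcal R(P',P)$ be the orthogonal polar factor of $P'P+(1-P')(1-P)$. It is smooth, maps the range of $P$ onto that of $P'$, and is the identity when $P=P'$.

Choose a constant linear isometry $e_0$ of $\mathbb R^n$ onto the range of $P_0$. Set $e_k=\mathcal R(P_k,P_{k-1})e_{k-1}$ on $\Omega_k$. Then $|De_k|\le|De_{k-1}|+C(|DP_k|+|DP_{k-1}|)$. Hence, on $B(x,2r_k)$,
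$$r_k|De_k|+|e_k-e_{k-1}|\le C\gamma_k(x),\qquad\gamma_k(x):=\sum_{j\le k}2^{j-k}b_j(x).\tag{7.2}$$
An $r_k$-separated set $S\subset Y$ splits into at most $C2^{(k-j)N}$ sets that are $100r_j$-separated. Therefore
$$\|\gamma_k\|_{\ell^q(S)}\le C\varepsilon\sum_{j\le k}2^{(j-k)(1-N/q)}\le C\varepsilon.\tag{7.3}$$

*The cocycle.* For $x,y\in Y$ with $r_{k+1}<|x-y|\le r_k$, define
$$I(x,y)=\tfrac12\big(e_k(x)+e_k(y)\big)^{\mathsf T}(y-x)\in\mathbb R^n,$$
and put $I(x,x)=0$. The vector $y-x$ is within $C\varepsilon|x-y|$ of the range of $e_k(x)$, and $|e_k(x)-e_k(y)|\le C\varepsilon$. So
$$\big||I(x,y)|-|x-y|\big|\le C\varepsilon|x-y|.\tag{7.4}$$

Given $R>0$, let $j$ be the largest index with $r_j\ge\min(R,r)$. Let $\Gamma_k(x)$ be the supremum of $\gamma_k$ on $Y\cap\overline B(x,R)$. Consider a triangle with vertex $x$ and diameter at most $R$. By (7.2), each of its sides $(y,z)$ satisfies
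$$|I(y,z)-e_j(x)^{\mathsf T}(z-y)|\le C\sum_{k\ge j}r_k\Gamma_k(x).$$
The linear terms cancel around the triangle. So, for each component of $I$,
$$a(x,R)\le C\sum_{k\ge j}2^{j-k}\Gamma_k(x).$$

Let $S$ be $R$-separated, and choose one point in each $Y\cap\overline B(x,R)$, $x\in S$. For $k\ge j$ we have $r_k\le2R$, so the chosen points split into at most $C$ families that are $r_k$-separated. Thus (7.3) gives $\|\Gamma_k\|_{\ell^q(S)}\le C\varepsilon$, and hence $\|a(\cdot,R)\|_{\ell^q(S)}\le C\varepsilon$.

By Hölder's inequality, (2.1) holds with $\theta=1-1/q$ and constant $C\varepsilon$. Lemma 2.1 gives $F:Y\to\mathbb R^n$ with $|F(y)-F(x)-I(x,y)|\le C\varepsilon|x-y|$. By (7.4), $F$ is $(1+C\varepsilon)$-bi-Lipschitz. ∎

We now check the hypotheses of Proposition 7.1 in the three cases of Theorem 4. In each case the image of the embedding is open, by invariance of domain.

**(a)** Condition (1) follows from Ahlfors regularity. Indeed, the part of $B(x,r)$ within $cr$ of an $(n-1)$-plane has $\mu$-measure at most $Ccr^n$.

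By (4.6), there is a point $z_0$ with
$$\operatorname*{avg}_{B(x,Cr)}|P-P(z_0)|\le C\|DP\|_{L^n(B(x,C'r))}.$$
Apply (4.3) and (4.4) to $u(z)=(1-P(z_0))z$, for which $|du|\le|P-P(z_0)|\le C$. This gives
$$\beta(x,r)^{2n^2}\le C\int_{B(x,C'r)}|DP|^n.$$
So $\beta\to0$ locally uniformly, and the sums in (2) with exponent $2n^2$ are bounded. Condition (2) follows with $q=2n^2+1$.

**(b)** Let $X$ be the graph of $u$. Tile $\mathbb R^n$ by cubes $Q$ of side $r$, and consider those meeting a fixed bounded set. Put $\epsilon_Q=\|D^2u\|_{L^n(3Q)}$, so that $\max_Q\epsilon_Q\to0$ as $r\to0$. The Sobolev–Poincaré inequality gives affine functions $\ell_Q$ with $|u-\ell_Q|\le C\epsilon_Qr$ on $3Q$. This two-sided approximation by an $n$-plane implies (1).

Put $J_Q=(1+|\nabla\ell_Q|^2)^{1/2}$. If $x\in X$ lies over $Q$, then $\beta(x,r)\le C\epsilon_Q/J_Q$. The graph over $Q$ lies in a box of height $CJ_Qr$, so it contains at most $CJ_Q$ points of an $r$-separated set $S$. Hence
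$$\sum_{x\in S}\beta(x,r)^{n+1}\le C\Big(\max_Q\epsilon_Q\Big)\sum_Q\epsilon_Q^n\longrightarrow0.$$

**(c)** We use two known properties of compact linearly locally contractible $n$-manifolds in $\mathbb R^N$, both valid for small $r$. First, $\mathcal H^n(X\cap B(x,r))\ge cr^n$ [Ki]. Second, $X\cap\overline B(x,r)$ is within Hausdorff distance $Cr\beta(x,3r)$ of an $n$-disc of radius $r$ [DV, Theorem 1.3]. The second property implies (1), since an $n$-disc is not close to any $(n-1)$-plane.

Let $\beta=\beta(x,r)>0$. Choose $x_0=x$ and $x_1,\dots,x_n$ as in (7.1). Some $x_{n+1}\in X\cap B(x,r)$ lies at distance at least $\beta r/2$ from their affine span. The resulting simplex has volume at least $c\beta r^{n+1}$.

If each vertex moves by at most $c'\beta r$, with $c'$ small, we still have $\mathcal K\ge c\beta/r$. These perturbed tuples have measure at least $(c\beta r)^{n(n+2)}$. Thus
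$$\beta(x,r)^{2n(n+2)}\le C\int_{(X\cap B(x,2r))^{n+2}}\mathcal K^{\,n(n+2)}\,d\mu^{n+2}.$$
Summing over an $r$-separated set gives at most $C$ times the energy of tuples of diameter at most $4r$. This tends to zero by dominated convergence, with the usual convention that $\mathcal K=0$ when all points coincide. So (2) holds with $q=2n(n+2)$. ∎
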